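\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{notn}[thm]{Notation}

\def\G{\mathrm G}
\def\H{\mathrm H}
\def\M{\mathrm M}
\def\T{\mathrm T}
\def\e{\mathrm e}
\def\g{\mathfrak g}
\def\V{\mathsf V}
\def\sL{\mathsf L}
\def\sB{\mathsf B}
\def\sT{\mathsf T}
\def\sG{\mathsf G}
\def\sH{\mathsf H}
\def\sP{\mathsf P}
\def\sU{\mathsf U}
\def\su{\mathsf u}
\def\sh{\mathsf h}
\def\sg{\mathsf g}
\def\mcB{\mathcal B}
\def\mcO{\mathcal O}
\def\mcH{\mathcal H}
\def\Kclass{\overline{\mathfrak s}}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\eps{\varepsilon}
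\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\hgt{ht}

\begin{document}

\title[The Hales--Moy--Prasad conjecture]{The Hales--Moy--Prasad conjecture in good and bad residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a connected reductive group over a $p$-adic field $F$ of
characteristic zero. Hales, Moy and Prasad conjectured that the local
character expansion of an irreducible representation of $\G(F)$ of depth $r$ is
valid on the whole Moy--Prasad domain $\g_{r+}$. Following work of Waldspurger,
DeBacker proved this for large $p$. We show that, if $\G$ is split and either has
connected center or is almost simple and not of type $A$, then the conjecture is
true if and only if $p$ is good for $\G$. The positive half is proved for all
tame groups in good characteristic whose center has no $p$-torsion in its
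component group. It also gives, for these groups, the description by a Fourier
transform of the Bernstein projector of a weak associate class. The negative
half is proved for every split group and every bad prime, at arbitrarily large
depth, and no change of exponential map can repair it.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite extension $F$ of $\mathbb Q_p$ and a connected reductive $F$-group
$\G$. We write $G = \G(F)$ and $\g = \Lie(\G)(F)$, and treat other groups in the
same way. Section \ref{sec: prelim} explains the rest of our notation.

Let $\pi$ be an irreducible admissible representation of $G$, with character
$\Theta_\pi$. By theorems of R.~Howe \cite{How74} and Harish-Chandra
\cite{HC99}, there are constants $c_\mcO(\pi)$, indexed by the nilpotent orbits
$\mcO$ in $\g^*$, such that
\begin{equation} \label{eqn: LCE}
\Theta_\pi(\exp X) = \sum_\mcO c_\mcO(\pi)\, \hat\mu_\mcO(X)
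\end{equation}
for all regular semisimple $X$ close enough to $0$. Most applications require
knowing how close. A.~Moy and G.~Prasad \cite{MP94} defined the depth
$\rho(\pi)$ of $\pi$, and they and T.~Hales conjectured that \eqref{eqn: LCE}
holds on the domain $\g_{\rho(\pi)+}$; see the introduction of \cite{DeB02}.

For small $r$ the exponential series need not converge on $\g_{r+}$, and one
uses a substitute $\e \colon \g_{r+} \to G_{r+}$, which we call an
$r$-exponential (Definition \ref{df: exponential}). The true exponential is one
for all large $r$. For all $r \ge 0$, one can use $X \mapsto 1 + X$ for
$\mathrm{GL}_n$, and the Cayley transform for classical groups with $p \ne 2$.
The conjecture then reads as follows.

\begin{conj}[Hales, Moy--Prasad] \label{conj: HMP}
Let $r \ge 0$, let $\e$ be an $r$-exponential, and suppose that
$\rho(\pi) \le r$. Then
$\Theta_\pi(\e(X)) = \sum_\mcO c_\mcO(\pi) \hat\mu_\mcO(X)$
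for every regular semisimple $X \in \g_{r+}$.
\end{conj}

J.-L.~Waldspurger \cite{Wal95} proved this at integral depth for a large class
of groups, and S.~DeBacker \cite{DeB02} proved it at all depths when $p$ is
large. DeBacker's hypotheses include a Jacobson--Morozov theory over the residue
field, and they force $p$ to grow with the rank. Much later work rests on his
method and inherits hypotheses of this kind. Examples are the expansions of
\cite{KM03} and \cite{Spi18}, the Plancherel identities of \cite{Kim04}, and the
description of Bernstein projectors that Y.~Kim, L.~Spice and S.~Varma deduce
from these in \cite{KSV20}.

It is therefore natural to ask for which $p$ the conjecture is true. The answer
is governed by the good primes. Recall that $p$ is \emph{bad} for $\G$ if
$p = 2$ and the absolute root system has a component not of type $A$, or $p = 3$
and it has an exceptional component, or $p = 5$ and it has a component of type
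$E_8$. Otherwise $p$ is \emph{good}. Hypothesis \ref{hyp: good} below asks that
$\G$ split over a tame extension, that $p$ be good, and that $p$ not divide the
number of geometric components of the center.

\begin{thm} \label{thm: good}
Assume Hypothesis \ref{hyp: good}. Then:
\begin{enumerate}[label=(\roman*)]
\item\label{thm: continuation} Let $r \ge 0$. A linear combination of
irreducible characters of depth at most $r$ that vanishes near $1$ vanishes on
all of $G_{r+}$.
\item\label{thm: HMP} Conjecture \ref{conj: HMP} holds for $\G$.
\end{enumerate}
\end{thm}

\begin{thm} \label{thm: bad}
Suppose that $\G$ is split and that $p$ is bad for $\G$. Let
$r \in \frac1p + \ZZ_{\ge 0}$. Then:
\begin{enumerate}[label=(\roman*)]
\item\label{thm: torus} There are a maximal torus $\mathrm S \subset \G$, and a
linear combination $\Theta$ of irreducible tempered characters of depth at most
$r$, such that $\Theta$ vanishes at all regular elements of $S$ near $1$, but
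not at all regular elements of $S \cap G_{r+}$.
\item\label{thm: failure} Let $\e \colon \g_{r+} \to G_{r+}$ be any
$G$-equivariant homeomorphism with $\e(0) = 1$. There is an irreducible tempered
representation $\pi$ of depth at most $r$ for which $\Theta_\pi \circ \e$ is not
a linear combination of the $\hat\mu_\mcO$ on $\g_{r+}$.
\end{enumerate}
\end{thm}

Taking $r$ large and $\e = \exp$ in Theorem \ref{thm: bad} disproves the
conjecture in its original form. To our knowledge, no counterexample was known.
Together the two theorems give the following.

\begin{cor} \label{cor: iff}
Suppose that $\G$ is split, and that it either has connected center or is almost
simple and not of type $A$. Then Conjecture \ref{conj: HMP} holds for $\G$ if
and only if $p$ is good for $\G$.
\end{cor}

For example, the conjecture holds for $\mathrm{Sp}_{2n}$, $n \ge 2$, exactly
when $p \ne 2$, and for split $E_8$ exactly when $p \ge 7$.

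The proof of Theorem \ref{thm: good} also applies to Bernstein projectors. Let
$\Kclass$ be a weak associate class of unrefined minimal $K$-types of depth
$r > 0$, that is, a class for the equivalence relation generated by
associativity \cite{Kim04}. Let $\g^*_{\Kclass}$ be the union of the dual blobs
of its members. The irreducible representations that contain a member of
$\Kclass$ form a union of Bernstein components, by the proof of
\cite[Lemma 2.10]{KSV20}, which uses only \cite{MP96}. Let $E_{\Kclass}$ be the
corresponding projector.

\begin{cor} \label{cor: projector}
Assume Hypothesis \ref{hyp: good}, and let $\e$ be an $r'$-exponential for some
$r' < r$. Then, for all $f \in C_c^\infty(G_r)$,
\[
E_{\Kclass}(f) = \int_{\g^*_{\Kclass}} \widehat{f \circ \e}\,(-\xi) \, d\xi .
\]
\end{cor}

For large $p$ this is \cite[Theorem 1.1(ii)]{KSV20}, itself a form of
\cite[Theorem 3.3.1]{Kim04}. Our proof needs neither good cosets nor a character
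expansion. Closely related projectors are studied by other methods in
\cite{BKV16}, \cite{MS20} and \cite{BL26}.

The proof of Theorem \ref{thm: good} follows the plan of \cite{Wal95} and
\cite{DeB02}; in particular, Proposition \ref{prop: descent} is a form of their
``descent and recovery''. We make two changes. First, we replace
$\mathfrak{sl}_2$-triples by the optimal cocharacters of G.~Kempf \cite{Kem78}.
These were used for unrefined minimal $K$-types in \cite{MP94}, and for
nilpotent orbits in good characteristic in \cite{Pre03} and \cite{McN04}.
Second, we do not parametrize or count nilpotent orbits. Instead we prove a
unique continuation theorem by an extremal argument. The hypothesis on $p$
enters once, through the smoothness of the stabilizers of nilpotent elements.

The proof of Theorem \ref{thm: bad} starts from T.~A.~Springer's observation
\cite{Spr66} that, in bad characteristic, bracketing with a regular nilpotent
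element fails to be surjective in positive height. On a suitable Moy--Prasad
quotient, the cokernel gives a modulus for regular nilpotent orbits. Unipotent
orbital integrals on the $p$-adic group do not see this modulus, but elliptic
orbital integrals do. A theorem of J.~Arthur \cite{Art93} turns these orbital
integrals into characters.

Some cases remain open. We do not treat groups such as $\mathrm{SL}_p$, for
which $p$ is good but divides the order of the center. Nor do we treat wildly
ramified groups, or non-split groups at bad primes. It would also be interesting
to know the exact range of validity of \eqref{eqn: LCE} when $p$ is bad.

\section{Notation and preliminaries} \label{sec: prelim}

Let $\mathfrak O$ be the ring of integers of $F$, $\varpi$ a uniformizer, and
$k$ the residue field, of order $q$. Fix a character $\Lambda$ of $F$ that is
trivial on $\varpi\mathfrak O$ but not on $\mathfrak O$. From now on $\G$ splits
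over a tame extension of $F$. Sans-serif letters denote objects over $k$.

\subsection{Buildings and Moy--Prasad quotients}

Let $\mcB(\G)$ be the enlarged building. For $x \in \mcB(\G)$ we have the
Moy--Prasad subgroups $G_{x, t} \supset G_{x, t+}$, and the lattices
$\g_{x, t} \supset \g_{x, t+}$ and $\g^*_{x, t} \supset \g^*_{x, t+}$. Their
unions over all $x$ are denoted by $G_t$, $G_{t+}$, $\g_t$, and so on. These are
open, closed and $G$-invariant \cite{AD02}. Put
\[
\V_{x, t} = \g_{x, t}/\g_{x, t+}, \qquad \V^*_{x, t} = \g^*_{x, t}/\g^*_{x, t+}.
\]
Then $\V^*_{x, -t}$ is the $k$-dual of $\V_{x, t}$. The reductive quotient
$\sL_x$ of $G_{x, 0}$ acts on these spaces. The bracket induces maps
$\V_{x, s} \times \V_{x, t} \to \V_{x, s + t}$ and
$\ad^* \colon \V_{x, s} \times \V^*_{x, t} \to \V^*_{x, s + t}$.

By a \emph{cocharacter} of $\sL_x$ we mean an element $\lambda$ of
$X_*(\mathsf S) \otimes \RR$, for some $k$-split torus
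$\mathsf S \subset \sL_x$. If $\mathsf W$ is a representation of $\sL_x$, then
$\mathsf W(\lambda \ge c)$ denotes the sum of the weight spaces of $\lambda$ of
weight at least $c$, and similarly for other conditions. We write $\sP_\lambda$
for the parabolic subgroup with non-negative weights, and $\sU_\lambda$ for its
unipotent radical. Fix a rational inner product on the cocharacters of a maximal
torus of $\G$, invariant under the Weyl and Galois groups. It gives each
cocharacter a length $\|\lambda\|$, and it gives the building a metric.

\begin{remark} \label{rmk: MP}
We use the following standard facts; see \cite{MP94, MP96, Adl98, KP23}.
\begin{enumerate}[label=(\alph*)]
\item\label{MP: iso} For $t > 0$ there are equivariant isomorphisms
$G_{x, t}/G_{x, t+} \to \V_{x, t}$, written $g \mapsto \bar g$, which carry
commutators to brackets. For large $t$ they are induced by the logarithm. If
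$g \in G_{x, t}$ and $\xi \in \g^*_{x, s}$, then $\Ad^*(g)\xi - \xi$ lies in
$\g^*_{x, s + t}$ and has image $\ad^*(\bar g)\bar\xi$ in $\V^*_{x, s + t}$.
\item\label{MP: rays} A cocharacter $\lambda$ of $\sL_x$ determines a germ of a
ray $\eps \mapsto x + \eps\lambda$ in $\mcB(\G)$. Every germ at $x$ arises in
this way, and $\sU_\lambda(k)$-conjugate cocharacters give the same germ. For
small $\eps > 0$, the lattices $\g_{x + \eps\lambda, t + \eps c}$ and
$\g_{x + \eps\lambda, (t + \eps c)+}$ are the preimages in $\g_{x, t}$ of
$\V_{x, t}(\lambda \ge c)$ and $\V_{x, t}(\lambda > c)$. The same holds for
$\g^*$ and, if $t > 0$, for $G$.
\item\label{MP: semicont} If $t > 0$ and $(x', t')$ is close to $(x, t)$, then
$G_{x, t+} \subset G_{x', t'+} \subset G_{x', t'} \subset G_{x, t}$. The
filtrations depend only on the image of $x$ in the reduced building, on which
$G$ acts cocompactly.
\item\label{MP: split} Suppose that $\G$ is split. Choose a split maximal torus
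$\T$ whose apartment contains $x$, with root system $\Phi$, and a Chevalley
model with special fiber $\sG \supset \sT$. Take the corresponding hyperspecial
point as origin. Deleting powers of $\varpi$ from coordinates identifies
$\V_{x, t}$ with the sum of the weight spaces $\sg_\alpha \subset \sg = \Lie(\sG)$
for which $\alpha \in \Phi \cup \{0\}$ and $\alpha(x) \equiv t \pmod \ZZ$. It
identifies $\V^*_{x, t}$ with the analogous subspace of $\sg^*$, and $\sL_x$
with the subgroup of $\sG$ generated by $\sT$ and the root groups with
$\alpha(x) \in \ZZ$. Brackets, pairings and actions are preserved.
\end{enumerate}
\end{remark}

\subsection{Degenerate cosets and optimal cocharacters}
\label{subsec: Kempf}

Let $v \in \V^*_{x, -t}$, which we also regard as a coset in $\g^*$. A
cocharacter $\lambda$ of $\sL_x$ is \emph{admissible} for $v$ if
$v \in \V^*_{x, -t}(\lambda \ge 1)$. We call $v$ \emph{degenerate} if it has an
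admissible cocharacter. By Remark \ref{rmk: MP}\ref{MP: rays}, a degenerate
coset lies in $\g^*_{(-t)+}$, and a non-degenerate coset is disjoint from
$\g^*_{(-t)+}$. A coset is degenerate exactly when it contains a nilpotent
element, so this is the notion used in \cite{MP94}.

An admissible cocharacter of least length is called \emph{optimal}, and we write
$\|v\|$ for this length. In particular $\|0\| = 0$. We use the following results
of \cite{Kem78}, valid for any representation of a connected reductive group
over a perfect field.
\begin{itemize}
\item If $v$ has an admissible cocharacter over $\bar k$, then it has an optimal
one over $k$, and this remains optimal over $\bar k$.
\item The optimal cocharacters all define the same parabolic subgroup $\sP_v$,
and they form one orbit under the rational points of its unipotent radical. Each
maximal split torus of $\sP_v$ contains exactly one of them.
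\item If $v \ne 0$, every $\bar k$-point of the group that stabilizes the line
through $v$ lies in $\sP_v$.
\end{itemize}

For $t > 0$, put $\chi_v(g) = \Lambda(\langle v, \bar g\rangle)$ for
$g \in G_{x, t}$. When $v$ is non-degenerate, $(G_{x, t}, \chi_v)$ is an
unrefined minimal $K$-type with dual blob $v$. An irreducible representation
that contains it has depth $t$, and any two unrefined minimal $K$-types in an
irreducible representation are associate \cite[Theorem 3.5]{MP96}. An
irreducible representation has depth at most $r$ exactly when it has a non-zero
$G_{x, r+}$-fixed vector for some $x$.

\subsection{Fourier transforms and substitutes for the exponential}

Normalize Haar measures so that $\vol(G_{x, t}) = \vol(\g_{x, t})$ for $t > 0$,
and give $\g^*$ the dual measure. For $\varphi \in C_c^\infty(\g)$, put
$\hat\varphi(\xi) = \int_\g \varphi(X)\Lambda(\langle\xi, X\rangle)\,dX$. Let
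$\mu_\mcO$ be an invariant measure on a nilpotent orbit $\mcO \subset \g^*$. The
distribution $\hat\mu_\mcO(\varphi) = \mu_\mcO(\hat\varphi)$ is represented by a
locally integrable function that is locally constant on the regular semisimple
set. By \cite{HC99}, this function satisfies
\begin{equation} \label{eqn: homogeneity}
\hat\mu_\mcO(\varpi^2 X) = q^{\dim \mcO}\, \hat\mu_\mcO(X).
\end{equation}

The next definition is modeled on the mock exponential maps of \cite{DeB02}.

\begin{df} \label{df: exponential}
Let $r \ge 0$. An \emph{$r$-exponential} is a $G$-equivariant homeomorphism
$\e \colon \g_{r+} \to G_{r+}$ with the following properties, for all
$x \in \mcB(\G)$ and all $t \ge s > r$.
\begin{enumerate}[label=(\alph*)]
\item We have $\e(\g_{x, s}) = G_{x, s}$, and $\e$ induces the isomorphism of
Remark \ref{rmk: MP}\ref{MP: iso}.
\item We have $\e(X + Y) \in \e(X)\e(Y)G_{x, t+}$ for all $X \in \g_{x, s}$ and
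$Y \in \g_{x, t}$.
\end{enumerate}
\end{df}

Such a map induces a surjection $\g_{x, s}/\g_{x, t} \to G_{x, s}/G_{x, t}$ of
finite sets of the same size, hence a bijection. It therefore preserves
measures. It also preserves centralizers, and so matches the regular semisimple
elements.

\begin{notn}
For $0 < s \le t$, let $\mcH(x; s, t)$ be the space of functions on
$G_{x, s}/G_{x, t+}$, extended by zero to $G$. For $v \in \V^*_{x, -t}$, let
$\mcH(x; s, t)_v$ be the subspace of those $f$ with $f(gh) = f(g)\chi_v(h)$ for
all $h \in G_{x, t}$. Then $\mcH(x; s, t)$ is the direct sum of these subspaces.
\end{notn}

\begin{remark} \label{rmk: Fourier support}
Let $\e$ be an $r$-exponential, let $s > r$, and let $f \in \mcH(x; s, t)_v$.
Then $f \circ \e$ transforms under translation by $\g_{x, t}$ through the
character $\Lambda(\langle v, \cdot\rangle)$. Hence $\widehat{f \circ \e}$ is
supported on the coset $-v$.
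\end{remark}

\subsection{The hypothesis on $p$}

\begin{hyp} \label{hyp: good}\hfill
\begin{enumerate}[label=(\roman*)]
\item The group $\G$ splits over a tame extension of $F$.
\item The prime $p$ is good for $\G$.
\item\label{hyp: center} The quotient $X^*/\ZZ\Phi$ of the absolute character
lattice by the root lattice has no $p$-torsion.
\end{enumerate}
\end{hyp}

Condition \ref{hyp: center} holds if the center of $\G$ is connected. It also
holds if $p$ is good and $\G$ is almost simple and not of type $A$. Thus
Corollary \ref{cor: iff} follows from Theorems \ref{thm: good} and
\ref{thm: bad}.

\section{The proof of Theorem \ref{thm: good} --- unique continuation in good
characteristic} \label{sec: good}

Hypothesis \ref{hyp: good} is assumed throughout this section.

\subsection{Centralizers of degenerate cosets}

\begin{prop} \label{prop: centralizer}
Let $v \in \V^*_{x, -t}$ be degenerate, with optimal cocharacter $\lambda$. Let
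$s \in \RR$. Every $Y \in \V_{x, s}$ with $\ad^*(Y)v = 0$ lies in
$\V_{x, s}(\lambda \ge 0)$.
\end{prop}

\begin{proof}
We may assume that $v \ne 0$.

We first reduce to the split case. Choose lifts $\tilde v$ and $\tilde Y$. By
Remark \ref{rmk: MP}\ref{MP: rays}, the admissible cocharacters correspond to
the germs of rays $\eps \mapsto y_\eps$ from $x$ for which
$\tilde v \in \g^*_{y_\eps, -t + \eps}$. By Subsection \ref{subsec: Kempf},
exactly one of these germs has least speed. Our assertion is that
$\tilde Y \in \g_{y_\eps, s}$ along that germ.

Let $F'/F$ be a tame Galois extension that splits $\G$. The filtrations of $\g$
and $\g^*$ are obtained by intersection from those over $F'$, and $\mcB(\G)$ is
the set of Galois-fixed points in the building over $F'$ \cite{Pra01, KP23}. The
germ of least speed over $F'$ is unique, hence Galois-fixed. So it lies in
$\mcB(\G)$, and is the germ of least speed over $F$. We may therefore assume
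that $\G$ is split.

We now use Remark \ref{rmk: MP}\ref{MP: split} and work over $\bar k$. The
element $v \in \sg^*$ has an admissible cocharacter in $\sG$. Let
$\sP \subset \sG$ be its optimal parabolic subgroup for the action of $\sG$. Let
$\mathsf N \subset \sG$ be the scheme-theoretic stabilizer of the line through
$v$.

We claim that $\mathsf N$ is smooth. By Hypothesis
\ref{hyp: good}\ref{hyp: center}, the map $\sG \to \sG_{\mathrm{ad}}$ is smooth.
Since $v$ kills a Cartan subalgebra, it comes from $\sg_{\mathrm{ad}}^*$. There
is also a smooth surjection $\sG' \to \sG_{\mathrm{ad}}$, where $\sG'$ is a
product of general linear groups and of simply connected, almost simple groups
not of type $A$. The stabilizers of the line in $\sG$ and in $\sG'$ are the
preimages of its stabilizer in $\sG_{\mathrm{ad}}$. So it suffices to treat
$\sG'$.

The group $\sG'$ satisfies the standard hypotheses of \cite[\S2.9]{Jan04}.
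Consequently its coadjoint and adjoint representations are isomorphic, the
stabilizer of a nilpotent element is smooth, and every nilpotent orbit is stable
under scaling \cite[\S\S2.9--2.10]{Jan04}. The stabilizer of the line is thus an
extension of $\mathbb G_m$ by a smooth group. This proves the claim.

Since $\mathsf N(\bar k) \subset \sP(\bar k)$, the claim gives
$\mathsf N \subset \sP$ as group schemes. In particular,
\begin{equation} \label{eqn: centralizer in p}
\{Y \in \sg \mid \ad^*(Y)v = 0\} \subset \Lie(\sP).
\end{equation}

It remains to show that $\lambda$ is optimal for $\sG$, and not only for
$\sL_x$. Let $\mathsf C \subset \sT_{\mathrm{ad}}$ be the diagonalizable
subgroup scheme whose character group is the image of the map
$\ZZ\Phi \to \RR/\ZZ$, $\alpha \mapsto \alpha(x)$. Then
$\sg^{\mathsf C} = \Lie(\sL_x)$. The vector $v$ is an eigenvector for
$\mathsf C$, so $\mathsf C$ lies in the image of $\mathsf N$, and hence in the
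image of $\sP$. Thus $\sP$ is a $\mathsf C$-fixed point of $\sG/\sP$.

Because $\mathsf C$ is linearly reductive, the fixed locus
$(\sG/\sP)^{\mathsf C}$ is smooth and projective. Its tangent space at a point
$\sP'$ is $(\sg/\Lie\sP')^{\mathsf C}$, which is the image of $\Lie(\sL_x)$. So
every $\sL_x$-orbit in the fixed locus is open, hence closed, and hence contains
a $\sT$-fixed point. It follows that $\sP$ contains a maximal torus of $\sL_x$.

This torus contains a cocharacter that is optimal for $\sG$. So the least length
of an admissible cocharacter is the same for $\sL_x$ as for $\sG$. Therefore
$\lambda$ is optimal for $\sG$, and $\Lie(\sP) = \sg(\lambda \ge 0)$. Now apply
\eqref{eqn: centralizer in p}.
\end{proof}

Part \ref{lead: optimal} of the next lemma is well known in invariant theory.

\begin{lm} \label{lm: leading term}
Let $v \in \V^* = \V^*_{x, -t}$ be degenerate, let $\lambda$ be optimal for $v$,
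and let $v_1$ be the component of $v$ in $\V^*(\lambda = 1)$.
\begin{enumerate}[label=(\roman*)]
\item\label{lead: optimal} The cocharacter $\lambda$ is optimal for $v_1$.
\item\label{lead: above} We have $v \in \sU_\lambda(k) \cdot v_1$.
\item\label{lead: below} If $w \in v_1 + \V^*(\lambda < 1)$ is degenerate and
$\|w\| \le \|\lambda\|$, then $w \in \sU_{-\lambda}(k) \cdot v_1$.
\end{enumerate}
\end{lm}

\begin{proof}
\ref{lead: optimal}
Since $v_1$ is an eigenvector for $\lambda$, the cocharacter $\lambda$ lies in
$\sP_{v_1}$. So there is an optimal cocharacter $\mu$ for $v_1$ that commutes
with $\lambda$, and $\|\mu\| \le \|\lambda\|$. For small $\eps > 0$, the
cocharacter $(1 - \eps)\lambda + \eps\mu$ is admissible for $v$. It is shorter
than $\lambda$ unless $\mu = \lambda$.

\ref{lead: above}
For $i > 0$, consider the map
\[
\V_{x, 0}(\lambda = i) \to \V^*(\lambda = 1 + i), \qquad Y \mapsto \ad^*(Y)v_1 .
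\]
Up to sign, its transpose is the map $Z \mapsto \ad^*(Z)v_1$ on
$\V_{x, t}(\lambda = -1 - i)$. The transpose is injective, by
\ref{lead: optimal} and Proposition \ref{prop: centralizer}. So the displayed
map is onto.

Apply Remark \ref{rmk: MP}\ref{MP: iso} at the point $x + \eps\lambda$. For each
$Y$ it gives an element of $\sU_\lambda(k)$ that acts on
$v_1 + \V^*(\lambda > 1)$ as translation by $\ad^*(Y)v_1$, modulo
$\V^*(\lambda > 1 + i)$. We can therefore remove the components of $v - v_1$ one
weight at a time.

\ref{lead: below}
The parabolic subgroups $\sP_w$ and $\sP_{-\lambda}$ share a maximal split
torus. This torus contains an optimal cocharacter $\mu$ for $w$, and a
$\sU_{-\lambda}(k)$-conjugate of $\lambda$. The set $v_1 + \V^*(\lambda < 1)$ is
stable under $\sU_{-\lambda}(k)$. So, after moving $w$ by this group, we may
assume that $\mu$ commutes with $\lambda$.

Then $\mu$ is admissible for each $\lambda$-weight component of $w$, and in
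particular for $v_1$. Since $\|\mu\| \le \|\lambda\|$, both $\mu$ and $\lambda$
are optimal for $v_1$. They commute, so they are equal. Hence
$w \in \V^*(\lambda \ge 1)$, which forces $w = v_1$.
\end{proof}

\subsection{Invariant distributions without deep types}

\begin{df}
Let $D$ be an invariant distribution on a $G$-invariant open subset $\Omega$ of
$G$. We say that $D$ \emph{has no types of depth $t$} if it vanishes on
$\mcH(x; s, t)_v$ whenever $0 < s \le t$, $G_s \subset \Omega$, and $v$ is
non-degenerate.
\end{df}

\begin{remark} \label{rmk: closed}
Suppose that $D$ is non-zero on $\mcH(x_n; s_n, t_n)$ for every $n$, and that
$(s_n, t_n) \to (s, t)$, where $s > 0$ and $G_s \subset \Omega$. Then $D$ is
non-zero on $\mcH(x; s, t)$ for some $x$. Indeed, after conjugating and passing
to a subsequence, we may assume that $x_n \to x$. Then
$\mcH(x_n; s_n, t_n) \subset \mcH(x; s, t)$ for large $n$, by Remark
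\ref{rmk: MP}\ref{MP: semicont}.
\end{remark}

\begin{prop} \label{prop: descent}
Let $s > 0$, and let $D$ be an invariant distribution on $G_s$. Suppose that $D$
has no types of any depth $t > s$, and that it vanishes on $\mcH(x; s, s)$ for
every $x$. Then $D = 0$.
\end{prop}

\begin{proof}
The spaces $\mcH(x; s, t)$, for varying $x$ and $t$, span $C_c^\infty(G_s)$.
Suppose that $D \ne 0$. By Remark \ref{rmk: closed}, there is a least $t \ge s$
such that $D$ is non-zero on some $\mcH(x; s, t)$. We have $t > s$. Choose $v$
and $f \in \mcH(x; s, t)_v$ with $D(f) \ne 0$. Then $v$ is degenerate; let
$\lambda$ be optimal for it.

For $g \in G_{x, s}$ and $h \in G_{x, t - s}$, Remark \ref{rmk: MP}\ref{MP: iso}
gives
\[
f(hgh^{-1}) = f(g)\, \Lambda(\langle v, [\bar h, \bar g]\rangle).
\]
Averaging over $h$ therefore replaces $f$ by its product $f'$ with the
characteristic function of $\{g \in G_{x, s} \mid \ad^*(\bar g)v = 0\}$. We have
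$f' \in \mcH(x; s, t)_v$ and $D(f') = D(f)$.

Put $y = x + \eps\lambda$, with $\eps > 0$ small. By Proposition
\ref{prop: centralizer}, the function $f'$ is supported on the preimage of
$\V_{x, s}(\lambda \ge 0)$, which is $G_{y, s}$. Since
$v \in \V^*_{x, -t}(\lambda \ge 1)$, the character $\chi_v$ is trivial on the
preimage of $\V_{x, t}(\lambda > -1)$, which is $G_{y, (t - \eps)+}$. Hence
$f' \in \mcH(y; s, t - \eps)$. This contradicts the choice of $t$.
\end{proof}

\begin{prop} \label{prop: continuation}
Let $r \ge 0$, and let $D$ be an invariant distribution on $G_{r+}$ that has no
types of any depth $t > r$. Suppose that, for all large $t$, it vanishes on
$\mcH(x; t, t)$ for every $x$. Then $D = 0$.
\end{prop}

\begin{proof}
The domain $G_{r+}$ is the union of the $G_s$ with $s > r$. By Proposition
\ref{prop: descent}, it suffices to show that $D$ vanishes on $\mcH(x; t, t)$
for all $x$ and all $t > r$. Suppose not. By Remark \ref{rmk: closed}, there is
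a greatest $t$ for which $D$ is non-zero on some $\mcH(x; t, t)$.

For $w \in \V^* = \V^*_{x, -t}$, put $m(w) = D(\chi_w)$, where $\chi_w$ is
extended by zero. The function $m$ is non-zero, $\sL_x(k)$-invariant, and
supported on degenerate elements. Choose $v$ in its support with $\|v\|$ as
large as possible, and let $\lambda$ be optimal for $v$. By Lemma
\ref{lm: leading term}\ref{lead: optimal} and \ref{lead: above}, we may assume
that $v \in \V^*(\lambda = 1)$.

By Lemma \ref{lm: leading term}\ref{lead: below}, every
$w \in v + \V^*(\lambda < 1)$ with $m(w) \ne 0$ is conjugate to $v$. So there is
no cancellation in the sum of these values, and the function
\[
f = \sum_{w \in v + \V^*(\lambda < 1)} \chi_w
\]
satisfies $D(f) \ne 0$.

The annihilator of $\V^*(\lambda < 1)$ is $\V_{x, t}(\lambda \le -1)$. Put
$y = x - \eps\lambda$, with $\eps > 0$ small. The preimage of this annihilator
is $G_{y, t + \eps}$, so $f$ is a multiple of the restriction of $\chi_v$ to
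$G_{y, t + \eps}$. Moreover $\chi_v$ is trivial on $G_{y, (t + \eps)+}$, which
is the preimage of $\V_{x, t}(\lambda < -1)$. Hence
$f \in \mcH(y; t + \eps, t + \eps)$. This contradicts the choice of $t$.
\end{proof}

\subsection{Characters and Bernstein projectors}

\begin{proof}[Proof of Theorem \ref{thm: good}]
Let $\pi$ be irreducible of depth at most $r$. Let $t > r$, let $v$ be
non-degenerate, and let $f \in \mcH(x; s, t)_v$. The operator $\pi(f)$ factors
through the projection onto the $\chi_{-v}$-isotypic subspace of $\pi$, and that
subspace is zero. So $\Theta_\pi$ has no types of depth $t$.

By Remark \ref{rmk: MP}\ref{MP: semicont}, every $G$-invariant neighborhood of
$1$ contains $G_t$ for large $t$. Part \ref{thm: continuation} now follows from
Proposition \ref{prop: continuation}.

For part \ref{thm: HMP}, define an invariant distribution on $G_{r+}$ by
\[
D(f) = \Theta_\pi(f) - \sum_\mcO c_\mcO(\pi)\, \hat\mu_\mcO(f \circ \e).
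\]
A non-degenerate coset contains no nilpotent element. So, by Remark
\ref{rmk: Fourier support}, $D$ has no types of any depth $t > r$. If $t$ is
large and $f \in \mcH(x; t, t)$, then $f \circ \e = f \circ \exp$, and
$D(f) = 0$ by \eqref{eqn: LCE}. Proposition \ref{prop: continuation} gives
$D = 0$.

Since $\e$ preserves measures, the two sides of the expansion agree almost
everywhere on $\g_{r+}$. Both are locally constant on the regular semisimple
set, so they agree there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: projector}]
Write $I(f)$ for the integral in the statement. We apply Proposition
\ref{prop: descent} to $E_{\Kclass} - I$, with $s = r$. Let $t \ge r$ and
$f \in \mcH(x; r, t)_v$, and suppose that either $t = r$ or $v$ is
non-degenerate. It suffices to show that $E_{\Kclass}(f) = I(f)$.

Put $f^\vee(g) = f(g^{-1})$, and let
$\epsilon_v = \vol(G_{x, t})^{-1}\chi_v^{-1}$ be the idempotent that projects
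onto $\chi_v$-isotypic vectors. Then
\[
E_{\Kclass}(f) = (E_{\Kclass} * f^\vee)(1) = (E_{\Kclass} * \epsilon_v * f^\vee)(1).
\]

Suppose that $(G_{x, t}, \chi_v) \in \Kclass$. Then $E_{\Kclass}$ acts as the
identity on every irreducible representation that contains $\chi_v$. So
$E_{\Kclass} * \epsilon_v = \epsilon_v$, and $E_{\Kclass}(f) = f(1)$. The coset
$v$ lies in $\g^*_{\Kclass}$, so $I(f) = f(1)$ by Remark
\ref{rmk: Fourier support} and Fourier inversion.

Suppose that $(G_{x, t}, \chi_v) \notin \Kclass$. We claim that no irreducible
representation contains both $\chi_v$ and a member of $\Kclass$. If $v$ is
non-degenerate, this follows from associativity. If $v$ is degenerate, then
$t = r$, and $\chi_v$ is trivial on a subgroup $G_{y, (r - \eps)+}$; so every
irreducible representation containing $\chi_v$ has depth less than $r$. Hence
$E_{\Kclass} * \epsilon_v = 0$ and $E_{\Kclass}(f) = 0$.

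In this case the coset $v$ is also disjoint from $\g^*_{\Kclass}$. This follows
from the definition of associativity if $t = r$ and $v$ is non-degenerate, and
otherwise from the first paragraph of Subsection \ref{subsec: Kempf}. So
$I(f) = 0$ as well.
\end{proof}

\section{The proof of Theorem \ref{thm: bad} --- failure of the expansion in bad
characteristic} \label{sec: bad}

In this section $\G$ is split, $p$ is bad for $\G$, and
$r \in \frac1p + \ZZ_{\ge 0}$.

\subsection{Regular nilpotent elements in bad characteristic}

For the moment, let $\sH$ be any split reductive $k$-group, with split maximal
torus $\sT$ and Borel subgroup $\sB \supset \sT$. Let $\su$ be the Lie algebra
of the unipotent radical of $\sB$. Write $\sh^i$ for the sum of the root spaces
of height $i$, and $v_i$ for the component of $v \in \su$ in $\sh^i$. We call
$v \in \su$ \emph{$\sB$-regular} if all its simple-root coordinates are
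non-zero. This property is preserved by $\sB$.

\begin{remark} \label{rmk: unique Borel}
If $v$ is $\sB$-regular and $\Ad(h)v \in \su$, then $h \in \sB$. Indeed, write
$h = b_1 w b_2$ by the Bruhat decomposition. The element $\Ad(b_2)v$ is
$\sB$-regular, so $w$ sends every simple root to a positive root, and $w = 1$.
Thus $\sB$ is the only Borel subgroup whose nilradical contains $v$.
\end{remark}

For a $\sB$-regular element $v$, put
\[
C(v) = \sh^{p + 1}/[v_1, \sh^p].
\]
The group $\sT_{\mathrm{ad}}(k)$ permutes the possible $v_1$ transitively. So
the order $N$ of $C(v)$ depends only on $k$ and the root system. We say that the
root system is \emph{obstructed} if $N > 1$. The next lemma follows from the
computations in \cite{Spr66}; we include a short proof.

\begin{lm} \label{lm: Springer}
If $p$ is bad for $\sH$, then the root system of $\sH$ is obstructed.
\end{lm}

\begin{proof}
We may assume that the root system is irreducible. The difference
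$\dim\sh^p - \dim\sh^{p + 1}$ is the multiplicity of $p$ as an exponent. The
tables in \cite{Bou68} show that a bad prime is never an exponent. So it
suffices to show that $\ad(v_1)$ is not injective on $\sh^p$.

Let $X_\alpha$ denote the root vectors of a Chevalley basis, and take $v_1$ to
be the sum of the simple ones. The $p$-th power $v_1^{[p]}$ lies in $\sh^p$ and
commutes with $v_1$. We show that it is non-zero. The projection of $\su$ to a
standard Levi subalgebra respects $p$-th powers, so we may check this in any
such subalgebra.

If $p = 2$, take adjacent simple roots $\alpha$ and $\beta$. Then
$(X_\alpha + X_\beta)^{[2]} = [X_\alpha, X_\beta] = \pm X_{\alpha + \beta}$.
If $p = 3$ and the type is $G_2$ or $F_4$, take adjacent simple roots with
$\alpha$ short and $\beta$ long. By Jacobson's formula, the component of
$(X_\alpha + X_\beta)^{[3]}$ of weight $2\alpha + \beta$ is
$\ad(X_\alpha)^2 X_\beta = \pm 2X_{2\alpha + \beta}$. In the remaining cases the
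type is $E_n$, and there is a Levi subsystem of type $A_p$. A nilpotent Jordan
block of size $p + 1$ has non-zero $p$-th power.
\end{proof}

\subsection{A function on a Moy--Prasad quotient}

By Lemma \ref{lm: Springer}, we can choose a Levi subgroup $\M$ of $\G$ that is
minimal among those with obstructed root system. Let $\mathrm A$ be its maximal
central torus, which is split. Put $\H = \M/\mathrm A$, a split semisimple
group. No proper Levi subgroup of $\H$ has obstructed root system.

Fix a split maximal torus $\T$ of $\H$, a Chevalley model with special fiber
$\sH \supset \sT$, and a Borel subgroup $\sB \supset \sT$. Let $x$ be the point
of the apartment of $\T$ with
\[
\alpha(x) = \hgt(\alpha)/p \quad \text{for every root } \alpha .
\]
By Remark \ref{rmk: MP}\ref{MP: split}, the quotient $H_{x, r}/H_{x, r+}$ is
identified with
\[
\V = \bigoplus_{i \equiv 1 \ (\mathrm{mod}\ p)} \sh^i .
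\]
The reductive quotient of $H_{x, 0}$ is identified with the subgroup
$\sL \subset \sH$ generated by $\sT$ and the root groups of height divisible by
$p$.

Call a Borel subgroup $\sB' \supset \sT$ \emph{adapted} if all its simple root
spaces lie in $\V$. For example, $\sB$ is adapted. The heights defined by an
adapted $\sB'$ agree modulo $p$ with those defined by $\sB$. So, with heights
now taken relative to $\sB'$, an element of $\V \cap \su'$ has the form
$v = v_1 + v_{p + 1} + v_{2p + 1} + \cdots$. Define a function on $\V$ by
\[
\phi_{\sB'}(v) =
\begin{cases}
N - 1 & \text{if $v$ is $\sB'$-regular and $v_{p + 1}$ is zero in $C(v)$,} \\
-1 & \text{if $v$ is $\sB'$-regular and $v_{p + 1}$ is non-zero in $C(v)$,} \\
0 & \text{otherwise.}
\end{cases}
\]
For fixed $v_1$, the sum of these values over the classes in $C(v)$ is zero.

The unipotent radical of $\sB' \cap \sL$ fixes $v_1$, and changes $v_{p + 1}$
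only by elements of $[v_1, \sh^p]$. So $\phi_{\sB'}$ is invariant under
$(\sB' \cap \sL)(k)$. The construction also commutes with the normalizer of
$\sT$ in $\sL(k)$. By the Bruhat decomposition of $\sL(k)$, we can therefore
define $\phi_{\sB''}$ unambiguously, by conjugation, for every
$\sL(k)$-conjugate $\sB''$ of an adapted Borel subgroup. Put
\[
\phi = \sum_{\sB''} \phi_{\sB''}.
\]
The summands have disjoint supports, by Remark \ref{rmk: unique Borel}. Thus
$\phi$ is real-valued and non-zero. It is invariant under $\sL(k)$, and under
every $k$-automorphism of $\sH$ that preserves $\sT$, $\sL$ and $\V$.

\begin{remark}
Suppose that $\H$ has type $C_2$ and $p = 2$, with simple roots $\alpha$ (short)
and $\beta$ (long). Then
$[X_\alpha, X_{\alpha + \beta}] = \pm 2X_{2\alpha + \beta} = 0$. The nilpotent
elements $X_\alpha + X_\beta + cX_{2\alpha + \beta}$ of $\V$ are therefore
pairwise non-conjugate under $\sL$. The value of $\phi$ on them is $q - 1$ if
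$c = 0$, and $-1$ otherwise.
\end{remark}

\begin{lm} \label{lm: sums}\hfill
\begin{enumerate}[label=(\roman*)]
\item\label{sums: Borel} Let $\sB' \supset \sT$ be any Borel subgroup, and let
$\su'_{\ge 2}$ be the sum of its non-simple positive root spaces. Let
$v \in \V \cap \su'$. Then $\phi(v) = 0$ unless $v$ is $\sB'$-regular, and
\[
\sum_{n \in \V \cap \su'_{\ge 2}} \phi(v + n) = 0 .
\]
\item\label{sums: parabolic} Let $\mu \in X_*(\T) \otimes \RR$ be non-zero, and
let $v \in \V(\mu \ge 0)$. Then
\[
\sum_{n \in \V(\mu > 0)} \phi(v + n) = 0 .
\]
\end{enumerate}
\end{lm}

\begin{proof}
\ref{sums: Borel}
If $\phi_{\sB''}(v) \ne 0$, then $\sB'' = \sB'$ by Remark
\ref{rmk: unique Borel}. So $v$ is $\sB'$-regular, and $\sB'$ is adapted. Hence
all terms of the sum vanish unless $v$ is $\sB'$-regular, in which case they are
the values $\phi_{\sB'}(v + n)$. The component of height $p + 1$ then meets each
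class in $C(v)$ equally often, and the sum is zero.

\ref{sums: parabolic}
We prove this for each $\phi_{\sB''}$ separately. The parabolic subgroup of
$\sL$ defined by $\mu$ preserves $\V(\mu \ge 0)$ and $\V(\mu > 0)$. By the
Bruhat decomposition, one of its $k$-points conjugates $\sB''$ to an adapted
Borel subgroup. So we may assume that $\sB'' = \sB'$ is adapted.

If $\mu$ is negative on a simple root of $\sB'$, then $\phi_{\sB'}$ vanishes on
$\V(\mu \ge 0)$. Otherwise $\mu$ is dominant, and it defines a proper standard
Levi subgroup. Group the terms $w = v + n$ according to all their components
other than $w_{p + 1}$. A group contributes only if its elements are
$\sB'$-regular. In that case, consider the map
\[
\sh^{p + 1}(\mu > 0) \to C(w).
\]
Its cokernel is the space $C$ for the Levi subgroup, which is zero by the
minimality of $\M$. So $w_{p + 1}$ meets each class in $C(w)$ equally often, and
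the group contributes zero.
\end{proof}

\begin{notn}
Let $f \in C_c^\infty(H)$ be the inflation of $\phi$ to $H_{x, r}$, extended by
zero. For an automorphism $\theta$ of $\H$, put
${}^\theta\! f = f \circ \theta^{-1}$.
\end{notn}

\begin{lm} \label{lm: canonical}
The function $f$ is supported on $H_{r+}$. It satisfies ${}^\theta\! f = f$ for
every $F$-automorphism $\theta$ of $\H$ that fixes $x$.
\end{lm}

\begin{proof}
Each element of the support of $\phi$ lies in $\V(\lambda > 0)$ for some
cocharacter $\lambda$ of $\sL$. Remark \ref{rmk: MP}\ref{MP: rays} gives the
first assertion.

The function $f$ is invariant under conjugation by $H_{x, 0}$, and this group
permutes transitively the apartments that contain $x$. So we may assume that
$\theta$ preserves $\T$. Then $\theta = \theta_0 \circ \Ad(\nu(\varpi))$, where
$\nu \in X_*(\T_{\mathrm{ad}})$ and $\theta_0$ is an automorphism of the
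Chevalley model that preserves its torus. Our identifications delete powers of
$\varpi$, so $\theta$ acts on $\V$ through the reduction of $\theta_0$. Since
$\theta$ fixes $x$, this reduction preserves $\sL$ and $\V$. It therefore fixes
$\phi$.
\end{proof}

Consequently ${}^\theta\! f$ depends only on the point $y = \theta x$. We denote
it by $f_y$. It is supported on $H_{y, r}$ and invariant under $H_{y, r+}$.

\subsection{The orbital integrals of $f$}

By the Iwasawa decomposition, every parabolic $F$-subgroup of $\H$ is
$H_{x, 0}$-conjugate to one that contains $\T$. We use this in both parts of the
next lemma.

\begin{lm} \label{lm: vanishing}
The orbital integral of $f$ vanishes
\begin{enumerate}[label=(\roman*)]
\item\label{van: nonelliptic} at every non-elliptic regular semisimple element,
and
\item\label{van: near 1} at every regular semisimple element sufficiently close
to $1$.
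\end{enumerate}
\end{lm}

\begin{proof}
\ref{van: nonelliptic}
By parabolic descent, it suffices to show that $\int_U f(mu)\,du = 0$ for every
proper parabolic subgroup $P$, with unipotent radical $U$, and every $m \in P$.
We may assume that $P$ is defined by some non-zero $\mu \in X_*(\T)$. The
integral is zero unless $mU$ meets $H_{x, r}$, so we may also assume that
$m \in P \cap H_{x, r}$. Then $\bar m \in \V(\mu \ge 0)$, and $U \cap H_{x, r}$
maps onto $\V(\mu > 0)$. Now apply Lemma \ref{lm: sums}\ref{sums: parabolic}.

\ref{van: near 1}
By Shalika's germ expansion \cite{Sha72}, it suffices to show that every
unipotent orbital integral of $f$ vanishes.

Let $u$ be a unipotent element with $f(u) \ne 0$. After conjugating by
$H_{x, 0}$, we may assume that $u$ lies in the unipotent radical $U'$ of a Borel
subgroup containing $\T$. By Lemma \ref{lm: sums}\ref{sums: Borel}, all the
simple-root coordinates of $u$ are non-zero. So only the regular unipotent
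orbits meet the support of $f$.

Let $\mcO$ be a regular unipotent $H$-orbit. Its orbital integral is
\[
\int_K \int_{\mcO \cap U} f(\kappa u \kappa^{-1}) \, du \, d\kappa,
\]
where $K$ is a hyperspecial subgroup, $U$ is the unipotent radical of a Borel
subgroup, and $du$ is Haar measure on $U$ \cite{Rao72}. It therefore suffices to
show that $\int_{\mcO \cap U'} f(u)\,du = 0$ for each $U'$ as above.

Let $U'_{\ge 2}$ be the product of the non-simple root groups in $U'$. Since $F$
has characteristic zero, the $U'$-conjugacy class of a regular element
$u \in U'$ is the whole coset $uU'_{\ge 2}$. So $\mcO \cap U'$ is a union of
such cosets. If a coset meets $H_{x, r}$, choose its representative $u$ in
$H_{x, r}$. The integral of $f$ over the coset is then a multiple of
$\sum_{n \in \V \cap \su'_{\ge 2}} \phi(\bar u + n)$. This is zero by Lemma
\ref{lm: sums}\ref{sums: Borel}.
\end{proof}

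\begin{lm} \label{lm: nonvanishing}
Let $\Sigma$ be a finite set of $F$-automorphisms of $\H$ that contains the
identity. Then $f_\Sigma = \sum_{\theta \in \Sigma} {}^\theta\! f$ has a
non-zero regular semisimple orbital integral.
\end{lm}

\begin{proof}
Regular semisimple orbital integrals are dense in the space of invariant
distributions \cite[Theorem 0]{Kaz86}. So it suffices to find an invariant
distribution $J$ with $J(f_\Sigma) \ne 0$. We take
\[
J(\varphi) = \sum_{y \in H \cdot x} \int_H \varphi(h) f_y(h) \, dh ,
\]
and must first show that this sum is finite.

Suppose that $\varphi$ is supported on $H_{z, r}$ and right invariant under
$H_{z, t}$, for some point $z$ and some $t > r$. Let $y \in H \cdot x$, and
choose an apartment that contains $y$ and $z$. We claim that
$\int \varphi f_y = 0$ if this apartment has a direction $\mu \ne 0$ such that
\begin{equation} \label{eqn: far}
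\alpha(z) - \alpha(y) \ge t - r
\quad \text{for every root $\alpha$ with } \langle\alpha, \mu\rangle > 0 .
\end{equation}

To prove the claim, conjugate so that $y = x$ and the apartment is that of $\T$.
Let $U_\mu$ be the group generated by the root groups $U_\alpha$ with
$\langle\alpha, \mu\rangle > 0$. For these roots, \eqref{eqn: far} gives
\[
U_\alpha \cap H_{x, r} \subset H_{z, t}
\qquad\text{and}\qquad
U_{-\alpha} \cap H_{z, r} \subset H_{x, r+}.
\]
By the first inclusion, $\varphi$ is right invariant under
$U_\mu \cap H_{x, r}$, which maps onto $\V(\mu > 0)$. The group
$H_{z, r} \cap H_{x, r}$ is the product of its intersections with $T$ and the
root groups. So, by the second inclusion, it maps into $\V(\mu \ge 0)$. The
claim now follows from Lemma \ref{lm: sums}\ref{sums: parabolic}.

Suppose that $y$ is far from $z$. Choose positive roots for which $z - y$ is
dominant. Some simple root then takes a value at least $t - r$ on $z - y$, and
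the corresponding fundamental coweight satisfies \eqref{eqn: far}. So only
finitely many $y \in H \cdot x$ contribute to $J(\varphi)$. All the $f_y$ are
supported on the open and closed set $H_{r+}$, and $C_c^\infty(H_{r+})$ is
spanned by functions $\varphi$ of the kind just considered. Thus $J$ is a
well-defined invariant distribution.

Finally, let $z = \theta x$ and $\varphi = f_z$. We may take $t$ as close to $r$
as we like. Then \eqref{eqn: far} holds with $\mu = z - y$ for any given
$y \ne z$. Hence $J(f_z)$ equals $\int f_z^2 > 0$ if $z \in H \cdot x$, and
equals $0$ otherwise. It follows that $J(f_\Sigma) \ge J(f) > 0$.
\end{proof}

\subsection{From orbital integrals to characters}

For elliptic regular $\gamma \in H$, write
$O_\gamma(\varphi) = \int_H \varphi(h\gamma h^{-1})\,dh$. We use the following
case of \cite[Theorem 5.1]{Art93}. Suppose that the non-elliptic regular
semisimple orbital integrals of $\varphi \in C_c^\infty(H)$ vanish. Then, for
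all elliptic regular $\gamma$,
\begin{equation} \label{eqn: Arthur}
O_\gamma(\varphi) = \sum_\tau a_\tau\, \Theta_\tau(\varphi)\, \Theta_{\tau^\vee}(\gamma).
\end{equation}
Here the $a_\tau$ are constants, $\tau$ runs over Arthur's elliptic tempered
virtual representations, and only finitely many terms are non-zero. Each $\tau$
is a linear combination of the constituents of one representation induced from a
discrete series. These constituents and their contragredients all have the same
depth \cite[Theorem 5.2]{MP96}.

\begin{proof}[Proof of Theorem \ref{thm: bad}\ref{thm: torus}]
By Lemma \ref{lm: vanishing}\ref{van: nonelliptic}, the formula
\eqref{eqn: Arthur} applies to $f$. Since $f$ is invariant under $H_{x, r+}$, we
have $\Theta_\tau(f) = 0$ unless $\tau$ has depth at most $r$. So there is a
linear combination $\Theta_H$ of tempered characters of depth at most $r$ such
that $\Theta_H(\gamma) = O_\gamma(f)$ for all elliptic regular $\gamma$.

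The kernel of $\M \to \H$ is a split torus. Hence $M \to H$ is onto, and it maps
each $M_{y, r+}$ onto the corresponding Moy--Prasad subgroup of $H$. Inflate
$\Theta_H$ to $M$, and let $\Theta$ be its normalized parabolic induction to
$G$. By \cite[Theorem 5.2]{MP96}, $\Theta$ is a linear combination of tempered
characters of depth at most $r$.

Let $\Sigma$ be a set of representatives for $N_G(M)/M$ that contains $1$, and
form $f_\Sigma$ using the action of $\Sigma$ on $\H$. By Lemmas
\ref{lm: canonical}, \ref{lm: vanishing} and \ref{lm: nonvanishing}, the set of
$\gamma \in M_{r+}$ whose image $\gamma_H \in H$ is elliptic regular and
satisfies $O_{\gamma_H}(f_\Sigma) \ne 0$ is non-empty. It is open, so it
contains an element $\gamma_1$ that is strongly regular in $G$. Let $\mathrm S$
be the centralizer of $\gamma_1$. The maximal split subtorus of $\mathrm S$ is
$\mathrm A$.

Let $\gamma \in S$ be strongly regular in $G$. If $g\gamma g^{-1} \in M$, then
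$g\mathrm S g^{-1}$ contains $\mathrm A$, and so $g$ normalizes $\mathrm A$ and
$\M$. Van Dijk's formula for induced characters \cite{vD72} therefore gives
\[
|D_G(\gamma)|^{1/2}\, \Theta(\gamma)
= |D_M(\gamma)|^{1/2} \sum_{w \in \Sigma} \Theta_H\bigl((w^{-1}\gamma w)_H\bigr)
= |D_M(\gamma)|^{1/2}\, O_{\gamma_H}(f_\Sigma),
\]
where $D_G$ and $D_M$ are the Weyl discriminants. By local constancy, this holds
for all regular $\gamma \in S$. The right-hand side vanishes for $\gamma$ near
$1$, by Lemma \ref{lm: vanishing}\ref{van: near 1}. It does not vanish at
$\gamma_1 \in S \cap G_{r+}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: bad}\ref{thm: failure}]
Keep $\Theta$, $\mathrm S$ and $\gamma_1$ as above. If the assertion fails, then
there are constants $c_\mcO$ with
$\Theta \circ \e = \sum_\mcO c_\mcO \hat\mu_\mcO$ on the regular semisimple
elements of $\g_{r+}$.

Put $X = \e^{-1}(\gamma_1)$ and $X_n = \varpi^{2n}X \in \g_{r+}$, for $n \ge 0$.
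Since $\e$ is an equivariant bijection, the elements $X$, $X_n$ and $\e(X_n)$
all have centralizer $S$ in $G$. So $X_n$ is regular semisimple, and $\e(X_n)$
is a regular element of $S$. By \eqref{eqn: homogeneity},
\[
\Theta(\e(X_n)) = \sum_\mcO c_\mcO\, \hat\mu_\mcO(X)\, q^{n \dim\mcO}
\qquad (n \ge 0).
\]
Since $\e(X_n) \to 1$, the left-hand side vanishes for all large $n$. The
right-hand side is a polynomial in $q^n$, so it vanishes for every $n$. Taking
$n = 0$ gives $\Theta(\gamma_1) = 0$, a contradiction.
\end{proof}

\end{document}
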